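\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=2.6cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,esint,times}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{{\R^n}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cW}{{\mathcal{W}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Logarithmic distortion bounds]
{Logarithmic distortion bounds on Jacobians and separated nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the distortion in two classical problems on $\Rn$. For a measurable density $\rho$ bounded away from zero and infinity, we improve the H\"older estimates of Rivi\`ere--Ye and McMullen by constructing a homeomorphism with Jacobian $\rho$ which, together with its inverse, has modulus of continuity $t\log^\alpha(1/t)$. Here $\alpha$ is any number greater than $5$, whatever the dimension. It follows that every separated net has a bijection onto $\Z^n$ that distorts distances in the ball of radius $R$ by at most a power of $\log R$. By examples of Dymond and Kalu\v{z}a, both results are optimal up to the value of the exponent. The proof replaces cubes by slowly elongating rectangles that are bisected one coordinate at a time, and uses concentration of measure to confine all large imbalances to a single direction.
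\end{abstract}

\maketitle

\section{{\bf Introduction}}
\label{sec:intro}

A {\em separated net} is a set $X\subset\Rn$ whose points are at mutual distance at least $\delta$ and which meets every closed ball of radius $\Delta$, for some $\delta,\Delta>0$. Nets serve as discrete models of Euclidean space in coarse geometry and in the theory of quasicrystals. Gromov~\cite{gromov} asked whether every separated net is bi-Lipschitz equivalent to $\Z^n$. Burago--Kleiner~\cite{bk1} and McMullen~\cite{mcm} showed that the answer is negative for $n\ge2$. Here, we study how much distortion is unavoidable.

The question has a continuous counterpart, the {\em prescribed Jacobian equation}. Given a density $\rho$ that is bounded away from zero and infinity, one looks for a homeomorphism $f$ such that
\begin{equation}
\label{eq-jac}
|f(E)|=\int_E\rho\qquad\text{for every Borel set }E\,.
\end{equation}
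For Lipschitz maps, this says that $|\det Df|=\rho$ almost everywhere. When $\rho$ is H\"older continuous, Dacorogna and Moser~\cite{dm} found solutions that gain a full derivative. The counterexamples in~\cite{bk1,mcm} come from densities for which Eq.~\eqref{eq-jac} has no bi-Lipschitz solution.

In the positive direction, Rivi\`ere--Ye~\cite{ry} and McMullen~\cite{mcm} proved that there is always a H\"older continuous solution, and McMullen deduced that every net is bi-H\"older equivalent to $\Z^n$. The exponent depends on the bounds for $\rho$. On the ball of radius $R$, the resulting bound on the distortion of a net is a power of $R$. Dymond and Kalu\v{z}a~\cite{dk} took up the problem of finding the correct modulus of continuity. They showed that for some $\alpha_0=\alpha_0(n)>0$, the modulus $t\log^{\alpha_0}(1/t)$ cannot always be attained by a map and its inverse, either for densities or for nets. This left open where the truth lies between a power of the logarithm and a power of the scale.

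Our first result shows that the loss is only logarithmic.

\begin{theorem}
\label{thm-jac}
Let $n\ge2$, $K\ge1$ and $\alpha>5$. For every measurable $\rho:\Rn\to[K^{-1},K]$, there is a homeomorphism $f$ of $\Rn$ that satisfies Eq.~\eqref{eq-jac} and
\begin{equation}
\label{eq-modulus}
|f^{\pm1}(x)-f^{\pm1}(y)|\le C\,|x-y|\,\log^\alpha\Bigl(2+\frac{R}{|x-y|}\Bigr)
\end{equation}
for all $R>0$ and all distinct $x,y$ with $|x|,|y|\le R$. The constant depends only on $n$, $K$ and $\alpha$. If $\rho$ has mean one on $[-1,1]^n$, then $f$ maps this cube onto itself and fixes its boundary pointwise.
\end{theorem}

The construction of Rivi\`ere and Ye cuts a cube in half along one coordinate after another, and each time moves the cut so that the two halves acquire the correct volumes. A cut multiplies the Lipschitz constant by $1+O(\eta)$, where $\eta$ is the difference between the means of $\rho$ on the halves. For a general density, each scale can cost a fixed factor. This is the source of the H\"older exponent.

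We modify this scheme in two ways. First, we show that imbalances of arbitrary size are harmless as long as they all occur in the same direction, because their costs telescope. What is needed is only that
\begin{equation}
\label{eq-dini}
\sum_{j\ge0}\eta_j<\infty\,,
\end{equation}
where $\eta_j$ measures the imbalances of generation $j$ in the other $n-1$ directions. Second, we arrange for Eq.~\eqref{eq-dini} to hold. To this end we use polar rectangles whose radial side, in generation $j$, is about $j^\alpha$ times as long as the other sides, and we twist space by a random Lipschitz path of rotations. Along its length, each rectangle then takes many independent samples of the density, and a concentration inequality shows that neighbouring rectangles have nearly the same mean. The eccentricity $j^\alpha$ is paid only once, when the rectangles are compared with cubes.

This strategy has a parallel in the work of Burchard, Dafni and Gibara~\cite{bdg} on rearrangements in BMO, which builds on Wik~\cite{wik}. They remove an exponential loss by passing from cubes to a {\em bisection basis} of rectangles, and control the price of the passage with a concentration inequality. They also use polar rectangles. The decomposition of $\Rn$ into shells, and the step from densities to nets, are due to McMullen~\cite{mcm}. Summability conditions like Eq.~\eqref{eq-dini}, but in all directions, underlie the rectifiability criteria in~\cite{bk2,acg}. That one direction may be exempted is reminiscent of gradient estimates for laminates, see~\cite{dong}.

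\smallskip
In Section~\ref{sec:nets}, we transfer Theorem~\ref{thm-jac} to the discrete setting.

\begin{theorem}
\label{thm-nets}
Let $n\ge2$ and $\alpha>5$. For every separated net $X\subset\Rn$, there is a bijection $f:X\to\Z^n$ such that $f$ and $f^{-1}$ satisfy Eq.~\eqref{eq-modulus} on their respective domains. The constant depends only on $n$, $\alpha$, $\delta$ and $\Delta$.
\end{theorem}

In particular, the restrictions of $f$ and $f^{-1}$ to the ball of radius $R\ge2$ have Lipschitz constants $O(\log^\alpha R)$. In the terminology of~\cite{dk}, every separated net is $\omega$-regular for $\omega(t)=t\log^\alpha(1/t)$. Together with the examples in~\cite{dk}, this identifies the scale on which the optimal modulus lies.

\begin{corollary*}
For $n\ge2$, let $\alpha_n$ be the infimum of those $\alpha>0$ for which every separated net in $\Rn$ has a bijection onto $\Z^n$ that satisfies Eq.~\eqref{eq-modulus} with some constant. Then $0<\alpha_n\le5$.
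\end{corollary*}

We do not determine $\alpha_n$, and we do not expect $5$ to be sharp. Related questions, where the Lipschitz condition is imposed on the map but not on its inverse, are studied in~\cite{dkk,dymond,gaspar}. There the map is allowed to fold, which is not possible here.

\section{{\bf Preliminaries}}
\label{sec:prelim}

\subsection{Densities and moduli}

Fix $n\ge2$ and $\alpha>5$. The letter $C$ denotes constants that depend only on $n$, $\alpha$ and the bounds named in the statement being proved. We write $|x|$ and $|x|_\infty$ for the Euclidean and maximum norms, $|E|$ for the volume of a set, and $\rho_E=\fint_E\rho$ for the mean of a function.

A {\em $K$-density} is a Borel function with values in $[K^{-1},K]$. A homeomorphism $\Phi$ {\em transports} $\rho$ to $\rho'$ if $\int_E\rho=\int_{\Phi(E)}\rho'$ for all Borel sets $E$. For bi-Lipschitz maps, this is equivalent to $(\rho'\circ\Phi)\Jac\Phi=\rho$ almost everywhere, where $\Jac\Phi=|\det D\Phi|$. Since such maps preserve null sets, the chain rule holds for them almost everywhere.

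It is convenient to work with
$$
\omega_R(t):=t\log^\alpha\Bigl(e^\alpha+\frac Rt\Bigr)\,,\qquad t,R>0\,,
$$
which is comparable to $t\log^\alpha(2+R/t)$. This function increases in both $t$ and $R$, and
\begin{equation}
\label{eq-omega}
\omega_R(t)\ge t\,,\qquad \omega_{cR}(ct)=c\,\omega_R(t)\quad(c>0)\,.
\end{equation}
Hence enlarging $t$ or $R$ by a constant factor enlarges $\omega_R(t)$ by at most that factor.

\subsection{Bisection}

A {\em box} is a closed $n$-dimensional rectangle. Its {\em normalized coordinates} are obtained by rescaling each side to $[0,1]$.

\begin{definition}
An {\em $\eps$-deformation} of a box $S$ is a homeomorphism $\Psi$ of $S$ that fixes $\partial S$ pointwise and satisfies $\Lip(\Psi^{\pm1}-\id)\le\eps$ in normalized coordinates.
\end{definition}

The composition of an $\eps_1$-deformation and an $\eps_2$-deformation is an $\eps$-deformation, where $1+\eps=(1+\eps_1)(1+\eps_2)$. We will use the following result of Rivi\`ere and Ye.

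\begin{lemma}[{\cite[Lemma 1]{ry}}]
\label{lem-RY}
Let the box $S$ be bisected into congruent boxes $S^-$ and $S^+$, and let $0<\beta_0\le\beta\le1-\beta_0$. There is a $C|1-2\beta|$-deformation of $S$ whose Jacobian equals $2\beta$ on $S^-$ and $2(1-\beta)$ on $S^+$. The constant depends only on $n$ and $\beta_0$.
\end{lemma}

The lemma is often stated with the bound on $\Psi-\id$ only, as in~\cite{dymond}. The bound for the inverse follows. Indeed, a Lipschitz homeomorphism whose Jacobian is bounded below is quasiconformal, so its inverse is a Sobolev map with derivative $(D\Psi)^{-1}\circ\Psi^{-1}$, see~\cite{vaisala}. This derivative is bounded by $C$, and $\Psi^{-1}-\id=-(\Psi-\id)\circ\Psi^{-1}$.

Let $\cW_0=\{[0,1]^n\}$, and obtain $\cW_{k+1}$ by bisecting each member of $\cW_k$, using the coordinate directions in cyclic order. The members of $\cW_k$ are false cubes in the sense of Wik~\cite{wik}: the ratio of any two sides is at most $2$. Consequently, $\eps$-deformations of the members of $\cW_k$ combine to a $2\eps$-deformation of the unit cube. The next lemma is the basic construction of~\cite{ry}. We include the proof to record the form of the bound.

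\begin{lemma}
\label{lem-dini}
Let $\theta$ be a $K$-density of mean one on $[0,1]^n$, and let $\theta_k$ be the step function that equals $\theta_W$ on each $W\in\cW_k$. If
$$
\eps:=\sum_{k\ge0}\|\theta_{k+1}-\theta_k\|_\infty\le\Gamma\,,
$$
then $\theta$ is the Jacobian of a $C\eps$-deformation of the unit cube.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem-RY} to each $W\in\cW_k$, with $2\beta=\theta_{W^-}/\theta_W$. This gives a deformation $\Psi_k$ of the unit cube, of size $C\|\theta_{k+1}-\theta_k\|_\infty$, that preserves each member of $\cW_k$ and has Jacobian $\theta_{k+1}/\theta_k$. By induction, $G_k=\Psi_0\circ\dots\circ\Psi_{k-1}$ has Jacobian $\theta_k$. It is an $(e^{C\eps}-1)$-deformation, and $e^{C\eps}-1\le C'\eps$ because $\eps\le\Gamma$.

For $l>k$, the map $G_k^{-1}\circ G_l$ preserves the members of $\cW_k$, whose diameters tend to zero. Thus $G_k$ and $G_k^{-1}$ converge uniformly, and the limit $\Psi$ of $G_k$ is a $C'\eps$-deformation. For $W\in\cW_k$ we have $\Psi(W)=G_k(W)$, and so $|\Psi(W)|=\int_W\theta$. By Lebesgue's differentiation theorem, $\Jac\Psi=\theta$ almost everywhere.
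\end{proof}

The lemma will be applied in two situations:
\begin{itemize}
\item[(i)] if $\theta$ is Lipschitz, then $\eps\le C\Lip(\theta)$;
\item[(ii)] if $\theta$ is constant on dyadic cubes of side $2^{-p}$, then $\eps\le np\,(\sup\theta-\inf\theta)$.
\end{itemize}

\subsection{Polar boxes}

Let $\Sigma=\{u\in\Rn:|u|_\infty=1\}$ be the surface of the cube, and set
$$
Z=[0,1]\times\Sigma\,,\qquad \partial Z=\{0,1\}\times\Sigma\,.
$$
We equip $Z$ with the product of Lebesgue measure and surface measure, and with the Euclidean distance of $\R^{n+1}$. This distance is comparable to the path metric on $Z$. The first coordinate will be called {\em radial}.

For $j\ge0$, let $\lambda_j$ be the largest power of $2$ that does not exceed $(j+1)^\alpha$, and set
\begin{equation}
\label{eq-sides}
w_j=\frac{2^{1-j}}{\lambda_j}\,.
\end{equation}
Then $\lambda_0=1$ and $1\le\lambda_{j+1}/\lambda_j\le C$. Divide each face of $\Sigma$ into closed $(n-1)$-dimensional cubes of side $w_j$, the {\em cubes of generation $j$}. Since they are faces of a grid in $\Rn$, two of them either intersect or lie at distance at least $w_j$ in the maximum norm.

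A {\em box of generation $j$} is a product $I\times Q$, where $I\subset[0,1]$ is a dyadic interval of length $2^{-j}$ and $Q$ is a cube of generation $j$. Its diameter is at most $C2^{-j}$. Generation $j+1$ arises from generation $j$ by one radial bisection and a bounded number of bisections in the other directions. For a density $\rho$ on $Z$, let $\rho_j$ be the step function that equals $\rho_S$ on each box $S$ of generation $j$.

\begin{definition}
\label{def-eta}
The {\em transversal oscillation} of $\rho$ in generation $j$ is
$$
\eta_j(\rho):=\max\,|\rho_{I\times Q}-\rho_{I\times Q'}|\,.
$$
The maximum is over all boxes $I\times Q$ and $I\times Q'$ of generation $j+1$, with the same interval $I$, such that the cubes of generation $j$ containing $Q$ and $Q'$ coincide or intersect.
\end{definition}

Note that $\eta_j(\rho)$ never compares means over different radial intervals.

\section{{\bf Prescribed Jacobians}}
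\label{sec:jac}

We first solve the equation on $Z$ under an assumption on the transversal oscillation. We then show that every density can be twisted into one that satisfies this assumption, and conclude with the proof of Theorem~\ref{thm-jac}.

\subsection{General criterion}

The goal of this subsection is the following statement.

\begin{lemma}
\label{lem-criterion}
Let $\rho$ be a $K$-density of mean one on $Z$, with $\sum_j\eta_j(\rho)\le\Gamma$. There is a homeomorphism $g$ of $Z$ that fixes $\partial Z$ pointwise, transports $\rho$ to $1$, and satisfies
$$
|g^{\pm1}(x)-g^{\pm1}(y)|\le C\omega_1(|x-y|)\,,\qquad x,y\in Z\,.
$$
\end{lemma}

In the next three lemmas, $\rho$ is a $K$-density of mean one on $Z$, and $\eta_j=\eta_j(\rho)\le K$. We begin by balancing the $2n$ boxes of generation zero.

\begin{lemma}
\label{lem-initial}
There is a $C$-bi-Lipschitz homeomorphism of $Z$ that fixes $\partial Z$ pointwise and transports $\rho_0$ to $1$.
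\end{lemma}

\begin{proof}
Order the boxes of generation zero so that consecutive ones lie over adjacent faces of $\Sigma$. Two consecutive boxes unfold into a single box that is bisected by their common face. By Lemma~\ref{lem-RY}, a density that takes constant values $a,b\in[\frac1{2K},2K]$ on the two halves is transported to $\frac12(a+b)$ by a $C$-deformation. It can therefore be transported to any other such pair of values with the same sum. We call this an exchange, and extend it to $Z$ by the identity.

Divide the line segment from $\rho_0$ to $1$ into $\lceil4nK^2\rceil$ equal steps. Each step is realized by $2n-1$ exchanges, the $i$th of which gives the $i$th box its new value and passes the difference on to the next box. The intermediate values differ by at most $\frac1{2K}$ from values on the segment, so they remain in $[\frac1{2K},2K]$.
\end{proof}

The radial bisections require more care. For a box $S=I\times Q$ of generation $j$, let $S^\pm=I^\pm\times Q$, where $I^-$ and $I^+$ are the left and right halves of $I$. The fraction of the mass of $S$ that lies in $S^-$ is
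$$
\beta_S=\frac{\rho_{S^-}}{2\rho_S}\in[2\beta_0,1-2\beta_0]\,,\qquad\text{where }\beta_0=\frac1{4K^2}\,.
$$
It need not be close to $\frac12$, but it changes slowly in the transversal directions.

\begin{lemma}
\label{lem-interp}
For each dyadic interval $I$ of length $2^{-j}$, there is a continuous function $\beta:\Sigma\to[\beta_0,1-\beta_0]$ whose restriction to each cube $Q$ of generation $j$ has mean $\beta_{I\times Q}$ and Lipschitz constant at most $C\eta_j/w_j$.
\end{lemma}

\begin{proof}
Write $\beta_Q$ for $\beta_{I\times Q}$. If $Q$ and $Q'$ intersect, then averaging over their subcubes shows that $|\rho_{I^\pm\times Q}-\rho_{I^\pm\times Q'}|\le\eta_j$. Hence $|\beta_Q-\beta_{Q'}|\le C\eta_j$. Define
$$
\bar\beta=\frac{\sum_Q\beta_Q\psi_Q}{\sum_Q\psi_Q}\,,\qquad
\psi_Q(u)=\Bigl(1-\frac{\dist_\infty(u,Q)}{w_j}\Bigr)_+\,.
$$
This is a continuous function with values in $[2\beta_0,1-2\beta_0]$. On a given cube $Q$, the denominator is at least $1$, and only the boundedly many cubes that intersect $Q$ contribute. Therefore $\bar\beta-\beta_Q$ is bounded by $C\eta_j$ on $Q$, and has Lipschitz constant at most $C\eta_j/w_j$ there.

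To restore the mean, choose a $C/w_j$-Lipschitz function $\chi:Q\to[0,1]$ that vanishes on the boundary of $Q$ and has mean at least $1-\beta_0/2$. On $Q$, set
$$
\beta=(1-\chi)\bar\beta+\chi c_Q\,,\qquad
c_Q=\beta_Q+\frac{\int_Q(1-\chi)(\beta_Q-\bar\beta)}{\int_Q\chi}\,.
$$
Then $\beta$ has mean $\beta_Q$, and agrees with $\bar\beta$ on the boundary of $Q$. Since $|c_Q-\beta_Q|\le\beta_0\min(1,C\eta_j)$, its range and its Lipschitz constant are as claimed.
\end{proof}

We can now pass from one generation to the next by a map whose derivative is almost diagonal.

\begin{lemma}
\label{lem-step}
For each $j\ge0$, there is a bi-Lipschitz homeomorphism $\Phi_j$ of $Z$ that fixes $\partial Z$ pointwise, maps every box $S$ of generation $j$ onto itself, and has Jacobian $\rho_{j+1}/\rho_j$. In the normalized coordinates of $S$,
\begin{equation}
\label{eq-step}
\bigl\|(D\Phi_j(x))^{\pm1}-\Lambda(x)^{\pm1}\bigr\|\le C\eta_j\,,\qquad
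\Lambda(x):=\diag\Bigl(\frac{\rho_{j+1}(x)}{\rho_S},1,\dots,1\Bigr)\,,
\end{equation}
for almost every $x\in S$.
\end{lemma}

\begin{proof}
The map is a composition of three factors. For the first, take $\beta$ from Lemma~\ref{lem-interp}. On each segment $I\times\{u\}$, let $H$ be the map that fixes the endpoints, is affine on both halves, and sends the midpoint to the point that divides the segment in the ratio $\beta(u):1-\beta(u)$. This defines a bi-Lipschitz homeomorphism of $Z$ that preserves the boxes of generation $j$. In the normalized coordinates $(t,v)$ of $S$, we have $H(t,v)=(h(t,v),v)$, where
$$
h(t,v)=\begin{cases}2\beta(v)\,t&\text{on }S^-\,,\\ 1-2(1-\beta(v))(1-t)&\text{on }S^+\,.\end{cases}
$$
On $S^\pm$, the Jacobian $\partial_th$ takes values in $[2\beta_0,2]$, is $C\eta_j$-Lipschitz, and has mean $\rho_{S^\pm}/\rho_S$. Moreover, $|\nabla_vh|\le C\eta_j$. It follows that
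\begin{equation}
\label{eq-DH}
\Bigl\|DH-\diag\Bigl(\frac{\rho_{S^\pm}}{\rho_S},1,\dots,1\Bigr)\Bigr\|\le C\eta_j\,,\qquad \|(DH)^{-1}\|\le C\qquad\text{on }S^\pm\,.
\end{equation}

The other two factors come from Lemma~\ref{lem-dini}, applied in the normalized coordinates of $S^\pm$. By case (i), there is a $C\eta_j$-deformation $\Psi$ of $S^\pm$ with Jacobian $(\rho_S/\rho_{S^\pm})\,\partial_th$. Then $H\circ\Psi^{-1}$ has constant Jacobian $\rho_{S^\pm}/\rho_S$ on $S^\pm$. Next, the values of $\rho_{j+1}$ on $S^\pm$ differ by at most $\eta_j$. By case (ii), with $2^p=w_j/w_{j+1}\le C$, there is a $C\eta_j$-deformation $V$ of $S^\pm$ with Jacobian $\rho_{j+1}/\rho_{S^\pm}$.

Since $\Psi$ and $V$ fix the boundaries of the half-boxes, they define homeomorphisms of $Z$. The composition
$$
\Phi_j=H\circ\Psi^{-1}\circ V
$$
has Jacobian $\rho_{j+1}/\rho_j$. The derivatives of $\Psi^{\pm1}$ and $V^{\pm1}$ are within $C\eta_j$ of the identity, and $|\rho_{j+1}-\rho_{S^\pm}|\le\eta_j$ on $S^\pm$. Together with Eq.~\eqref{eq-DH}, this gives $\|D\Phi_j-\Lambda\|\le C\eta_j$ and $\|(D\Phi_j)^{-1}\|\le C$. The bound for the inverse follows from the identity $(D\Phi_j)^{-1}-\Lambda^{-1}=(D\Phi_j)^{-1}(\Lambda-D\Phi_j)\Lambda^{-1}$.
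\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-criterion}]
Split a tangent vector at $x\in Z$ as $\xi=(\xi_0,\xi')$, where $\xi_0$ is the radial component, and define
$$
\|\xi\|_{j,x}:=\rho_j(x)\,|\xi_0|+\lambda_j|\xi'|\,.
$$
The weight $\rho_j$ is what makes the radial factors telescope. On the interior of a box of generation $j$, this norm does not depend on $x$. By Eq.~\eqref{eq-sides}, it is equivalent to $2^{-j}$ times the Euclidean norm in normalized coordinates, with constants independent of $j$. Eq.~\eqref{eq-step} therefore shows that for almost every $x$, the norm $\|D\Phi_j(x)\xi\|_{j,\Phi_j(x)}$ differs by a factor of at most $e^{C\eta_j}$ from
$$
\|\Lambda(x)\xi\|_{j,x}=\rho_{j+1}(x)\,|\xi_0|+\lambda_j|\xi'|\,.
$$
Since $\lambda_j\le\lambda_{j+1}$, we obtain
\begin{equation}
\label{eq-norms}
e^{-C\eta_j}\,\frac{\lambda_j}{\lambda_{j+1}}\,\|\xi\|_{j+1,x}
\ \le\ \|D\Phi_j(x)\xi\|_{j,\Phi_j(x)}
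\ \le\ e^{C\eta_j}\,\|\xi\|_{j+1,x}\,.
\end{equation}

Let $G_k=\Phi_0\circ\dots\circ\Phi_{k-1}$. Multiplying the inequalities in Eq.~\eqref{eq-norms} along the orbit of $x$ yields
$$
e^{-C\Gamma}\lambda_k^{-1}\|\xi\|_{k,x}\le\|DG_k(x)\xi\|_{0,G_k(x)}\le e^{C\Gamma}\|\xi\|_{k,x}\,.
$$
As $K^{-1}|\xi|\le\|\xi\|_{k,x}\le C\lambda_k|\xi|$ and $\lambda_0=1$, the derivatives of $G_k$ and $G_k^{-1}$ are bounded by $C\lambda_k$ almost everywhere. Both maps are Lipschitz and preserve the boxes of generation zero, which are convex. Hence their Lipschitz constants are at most $C\lambda_k$ on each of these boxes, and so on $Z$. Let $g_k$ be $G_k$ followed by the map from Lemma~\ref{lem-initial}. Then $g_k$ fixes $\partial Z$, transports $\rho_k$ to $1$, and
\begin{equation}
\label{eq-gk}
\Lip(g_k^{\pm1})\le C\lambda_k\,.
\end{equation}

For $l>k$, the map $g_k^{-1}\circ g_l$ preserves the boxes of generation $k$, so that it and its inverse move points by at most $C2^{-k}$. Consequently,
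\begin{equation}
\label{eq-cauchy}
\sup_Z|g_l^{\pm1}-g_k^{\pm1}|\le C\lambda_k2^{-k}\,.
\end{equation}
Thus $g_k$ and $g_k^{-1}$ converge uniformly to a homeomorphism $g$ and its inverse. For every box $S$ of generation $k$, we have $g(S)=g_k(S)$, and hence $|g(S)|=\int_S\rho$. Two such images overlap in a null set, because $g_k$ is Lipschitz. Every open subset of $Z$ is a countable union of non-overlapping boxes, and so $g$ transports $\rho$ to $1$.

Finally, given $t=|x-y|>0$, let $k\ge0$ be the least integer with $2^{-k}\le t$. By Eqs.~\eqref{eq-gk} and~\eqref{eq-cauchy},
$$
|g^{\pm1}(x)-g^{\pm1}(y)|\le C\lambda_k(t+2^{-k})\le C(k+1)^\alpha\,t\le C\omega_1(t)\,.
$$
\end{proof}

\subsection{Random twists}

Fix a random skew-symmetric $n\times n$ matrix $Y$ that has a smooth, compactly supported probability density. We take the support so small that the exponential map is a diffeomorphism on a ball about $0$ containing three times the support. A small random rotation then forgets displacements that are smaller still.

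\begin{lemma}
\label{lem-rotation}
If $\phi$ is a Borel function on the unit sphere with $|\phi|\le1$, and $0<a\le2$, then for all unit vectors $v$ and $v'$,
$$
\bigl|\E\,\phi(e^{aY}v)-\E\,\phi(e^{aY}v')\bigr|\le C\,\frac{|v-v'|}{a}\,.
$$
\end{lemma}

\begin{proof}
Equip $SO(n)$ with a bi-invariant Riemannian metric, and let $d$ be its dimension. The random rotation $e^{aY}$ has a smooth density $p$ with respect to Haar measure. This density is supported on a set of measure at most $Ca^d$ and satisfies $|\nabla p|\le Ca^{-d-1}$. Hence $\int|\nabla p|\le C/a$.

Choose a rotation $U_0$ with $U_0v=v'$ at distance at most $C|v-v'|$ from the identity. The difference in question equals
$$
\int\phi(Uv)\bigl(p(U)-p(UU_0^{-1})\bigr)\,dU\,,
$$
whose absolute value is at most $C|v-v'|\int|\nabla p|$.
\end{proof}

We also need Hoeffding's inequality~\cite{hoeffding}: if $D$ is the average of $N$ independent random variables with values in $[-b,b]$, then
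\begin{equation}
\label{eq-hoeffding}
\mathbb P\bigl(|D-\E D|>t\bigr)\le2\exp\Bigl(-\frac{Nt^2}{2b^2}\Bigr)\,,\qquad t>0\,.
\end{equation}

\begin{lemma}
\label{lem-twist}
Let $\rho$ be a $K$-density on $Z$, and set $K'=n^{n/2}K$. There are a $K'$-density $\tilde\rho$ on $Z$ with $\sum_j\eta_j(\tilde\rho)\le C$, and a $C$-bi-Lipschitz homeomorphism $T$ of $Z$ that fixes $\partial Z$ pointwise and transports $\tilde\rho$ to $\rho$.
\end{lemma}

\begin{proof}
Write $\alpha=5+4\gamma$ with $\gamma>0$, and set
$$
a_j=(j+1)^{1+\gamma}w_j\,,\qquad N_j=\bigl\lceil(j+1)^{3+2\gamma}\bigr\rceil\,.
$$
By Eq.~\eqref{eq-sides}, $a_j\le2$ and $\sum_ja_j<\infty$. Divide each dyadic interval of length $2^{-j-1}$ into $N_j$ equal intervals $J$. Let $\tau_J$ be the tent function of height one on $J$, and define
$$
O_j(s)=\exp\bigl(a_j\tau_J(s)Y_{j,J}\bigr)\,,\qquad s\in J\,,
$$
where all the $Y_{j,J}$ are independent copies of $Y$. Then $O_j$ is a path in $SO(n)$ that starts and ends at the identity, stays within $Ca_j$ of it, and satisfies
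$$
\Lip(O_j)\le Ca_j2^jN_j\le C\,\frac{(j+1)^{4+3\gamma}}{\lambda_j}\le C(j+1)^{-1-\gamma}\,.
$$
Therefore the product $O=O_0O_1O_2\cdots$ converges uniformly to a $C$-Lipschitz path in $SO(n)$, for every outcome of the $Y_{j,J}$.

The radial projection $\pi(u)=u/|u|$ is a bi-Lipschitz map from $\Sigma$ onto the unit sphere. It carries the measure with density $\kappa(u)=|u|^{-n}$ to the rotation-invariant surface measure. Define
$$
T(s,u)=\bigl(s,\pi^{-1}(O(s)\pi(u))\bigr)\,,\qquad
\tilde\rho=\kappa\cdot\Bigl(\frac\rho\kappa\circ T\Bigr)\,.
$$
The map $T$ is $C$-bi-Lipschitz, fixes $\partial Z$, and transports $\kappa$ to itself. It thus transports $\tilde\rho$ to $\rho$. Since $n^{-n/2}\le\kappa\le1$, the function $\tilde\rho$ is a $K'$-density. It remains to bound its transversal oscillation with positive probability.

Fix $j$ and a triple $I,Q,Q'$ as in Definition~\ref{def-eta}. The interval $I$ consists of $N_j$ intervals $J$, and
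$$
D:=\tilde\rho_{I\times Q}-\tilde\rho_{I\times Q'}
=\frac1{N_j}\sum_{J\subset I}\bigl(\tilde\rho_{J\times Q}-\tilde\rho_{J\times Q'}\bigr)\,.
$$
Condition on the paths $O_i$ with $i\ne j$, and write $\E'$ for the conditional expectation. The term indexed by $J$ then depends only on $Y_{j,J}$. So the terms are conditionally independent, with values in $[-K',K']$.

We first estimate $\E'D$. For $s\in J$, we can write $\tilde\rho(s,u)=\kappa(u)\,\phi_s(O_j(s)v_s(u))$, where
$$
\phi_s(z)=\frac\rho\kappa\bigl(s,\pi^{-1}(O_0(s)\cdots O_{j-1}(s)z)\bigr)\,,\qquad
v_s(u)=O_{j+1}(s)O_{j+2}(s)\cdots\pi(u)
$$
are fixed by the conditioning. If $u\in Q$ and $u'\in Q'$, then $|\kappa(u)-\kappa(u')|$ and $|v_s(u)-v_s(u')|$ are at most $Cw_j$. Lemma~\ref{lem-rotation}, with $a=a_j\tau_J(s)$, implies that
$$
\bigl|\E'\tilde\rho(s,u)-\E'\tilde\rho(s,u')\bigr|\le Cw_j+C\min\Bigl(1,\frac{w_j}{a_j\tau_J(s)}\Bigr)\,.
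$$
We average over $s$, $u$ and $u'$. The values of $\tau_J$ are uniformly distributed on $[0,1]$, and $\int_0^1\min(1,q/\tau)\,d\tau=q\,(1+\log\frac1q)$ for $0<q\le1$. With $q=w_j/a_j=(j+1)^{-1-\gamma}$ and $w_j\le2q$, this gives
\begin{equation}
\label{eq-mean}
|\E'D|\le C(j+1)^{-1-\gamma}\log(j+2)\,.
\end{equation}

For the fluctuation, Eq.~\eqref{eq-hoeffding} and the choice of $N_j$ show that for any $L>0$,
$$
\mathbb P\bigl(|D-\E'D|>L(j+1)^{-1-\gamma}\bigr)\le2\exp\Bigl(-\frac{L^2(j+1)}{2K'^2}\Bigr)\,.
$$
There are at most $e^{C(j+1)}$ triples in generation $j$. If $L=L(n,K,\alpha)$ is large enough, these probabilities sum to less than one over all triples and all generations. For an outcome where none of the events occurs, Eq.~\eqref{eq-mean} yields
$$
\eta_j(\tilde\rho)\le C(j+1)^{-1-\gamma}\log(j+2)\qquad\text{for all }j\ge0\,,
$$
and the right-hand side is summable.
\end{proof}

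The theorem now follows by working on one shell at a time.

\begin{proof}[Proof of Theorem~\ref{thm-jac}]
After a change on a null set, $\rho$ is Borel. For $k\in\Z$, consider the shell $A_k=\{x:2^k\le|x|_\infty\le2^{k+1}\}$. The polar coordinates
$$
s=\frac{(2^{-k}|x|_\infty)^n-1}{2^n-1}\,,\qquad u=\frac x{|x|_\infty}
$$
identify $A_k$ with $Z$. They multiply volumes by a constant, and distances by $2^{-k}$ up to a factor depending only on $n$.

Apply Lemma~\ref{lem-twist} to the $K^2$-density $\rho/\rho_{A_k}$, which has mean one. Then apply Lemma~\ref{lem-criterion} to the resulting density $\tilde\rho$, which also has mean one. In the original coordinates, $g\circ T^{-1}$ is a homeomorphism $F_k$ of $A_k$ that fixes $\partial A_k$ pointwise and transports $\rho$ to the constant $\rho_{A_k}$. By Eq.~\eqref{eq-omega},
\begin{equation}
\label{eq-shell}
|F_k^{\pm1}(x)-F_k^{\pm1}(y)|\le C\omega_{2^k}(|x-y|)\,,\qquad x,y\in A_k\,.
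\end{equation}
The maps $F_k$ combine to a homeomorphism $F$ of $\Rn$ with $F(0)=0$. It transports $\rho$ to the function $\bar\rho$ that equals $\rho_{A_k}$ on $A_k$.

We claim that
\begin{equation}
\label{eq-global}
|F^{\pm1}(x)-F^{\pm1}(y)|\le C\omega_R(|x-y|)\qquad\text{for }|x|,|y|\le R\,.
\end{equation}
Assume that $x\ne y$ and $|y|_\infty\le|x|_\infty$, and choose $k$ with $2^k\le|x|_\infty<2^{k+1}$. If $|x-y|\ge\frac14|x|_\infty$, then the left-hand side is at most $C2^k\le C|x-y|$, because $F$ preserves the shells. Otherwise, the segment from $x$ to $y$ lies in $A_{k-1}\cup A_k$. By the convexity of the norm, it splits into at most three segments, each contained in one shell. Since $2^k\le R$, Eq.~\eqref{eq-global} follows by applying Eq.~\eqref{eq-shell} to each of them.

It remains to correct the volumes of the shells. Define $P(0)=0$ and
$$
P(x)=r(|x|_\infty)\,\frac x{|x|_\infty}\,,\qquad\text{where}\quad
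r(t)^n=2^{-n}\int_{\{|z|_\infty\le t\}}\bar\rho(z)\,dz\,.
$$
Both $r(t)/t$ and $r'(t)$ lie between $C^{-1}$ and $C$, so $P$ is $C$-bi-Lipschitz. As $\bar\rho$ depends only on $|x|_\infty$, the map $P$ transports $\bar\rho$ to $1$. Hence $f=P\circ F$ satisfies Eq.~\eqref{eq-jac}, and Eqs.~\eqref{eq-omega} and~\eqref{eq-global} imply Eq.~\eqref{eq-modulus}.

If $\rho$ has mean one on $[-1,1]^n$, then $r(1)=1$. In this case both $F$ and $P$ preserve the cube and fix its boundary pointwise.
\end{proof}

\section{{\bf Separated nets}}
\label{sec:nets}

To prove Theorem~\ref{thm-nets}, we assign unit mass to each Voronoi cell of the net and apply Theorem~\ref{thm-jac}. The images of the cells are then matched with unit cubes, by the following argument from~\cite{mcm}.

\begin{lemma}
\label{lem-hall}
Let $\{U_x\}_{x\in X}$ be a locally finite cover of $\Rn$ by compact sets of volume one, any two of which intersect in a null set. There is a bijection $f:X\to\Z^n$ such that $U_x$ meets $f(x)+[0,1]^n$ for every $x\in X$.
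\end{lemma}

\begin{proof}
Join $x\in X$ to $p\in\Z^n$ whenever $U_x$ meets $p+[0,1]^n$. Every vertex of this bipartite graph has finite degree. The union of any $k$ sets from either family has volume $k$, and therefore meets at least $k$ sets from the other family. Hall's theorem for locally finite graphs provides injections along edges in both directions. The Schr\"oder--Bernstein construction combines them into a bijection along edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-nets}]
The closed Voronoi cell $V_x$ of a point $x\in X$ lies between the balls of radii $\delta/2$ and $\Delta$ about $x$. The function $\rho$ that equals $1/|V_x|$ in the interior of each cell, and $1$ on the boundaries of the cells, is thus a $K$-density with $K=K(n,\delta,\Delta)$. Let $F$ be the homeomorphism given by Theorem~\ref{thm-jac}. By Eq.~\eqref{eq-jac}, the sets $U_x=F(V_x)$ satisfy the hypotheses of Lemma~\ref{lem-hall}. We obtain a bijection $f:X\to\Z^n$ and points $x'\in V_x$ such that
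\begin{equation}
\label{eq-match}
|x'-x|\le\Delta\,,\qquad |F(x')-f(x)|\le\sqrt n\,.
\end{equation}

Let $x,y\in X$ be distinct, with $|x|,|y|\le R$. Since $|x-y|\ge\delta$ and $R\ge\delta/2$, Eq.~\eqref{eq-match} gives $|x'-y'|\le C|x-y|$ and $|x'|,|y'|\le CR$. Using Eqs.~\eqref{eq-modulus} and~\eqref{eq-omega} for $F$, we find that
$$
|f(x)-f(y)|\le2\sqrt n+|F(x')-F(y')|\le C\omega_R(|x-y|)\,.
$$

For the inverse, let $p=f(x)$ and $q=f(y)$ be distinct, with $|p|,|q|\le R$. Now $|p-q|\ge1$ and $R\ge\frac12$, so Eq.~\eqref{eq-match} gives $|F(x')-F(y')|\le C|p-q|$ and $|F(x')|,|F(y')|\le CR$. The estimate for $F^{-1}$ yields
$$
|f^{-1}(p)-f^{-1}(q)|\le2\Delta+|x'-y'|\le C\omega_R(|p-q|)\,,
$$
which completes the proof.
\end{proof}

\end{document}
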